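\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\BS}{BS}

\begin{document}

\title{The surface group conjecture for virtually indicable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a finitely presented group has a subgroup of finite index that maps onto $\Z$. If all of its finitely generated subgroups of infinite index are free, then it is a free group, a surface group, or a solvable Baumslag--Solitar group. In particular, the surface group conjecture holds for virtually indicable groups. The proof shows that a finitely presented (locally free)-by-$\Z$ group either splits acylindrically or contains the mapping torus of an injective endomorphism of a non-trivial finite rank free group.
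\end{abstract}

\maketitle

\section{Introduction}

\begin{theorem}[Johansson \cite{johansson}]\label{t:johansson}
In a surface group,\footnote{the fundamental group of a closed aspherical surface} every subgroup of infinite index is free.
\end{theorem}

Free groups have the same property. The assertion that there are no other infinite finitely presented examples is known as the {\it surface group conjecture}, see \cite[Question~0.1]{wilton} and \cite{kmr}. If only the finitely generated subgroups of infinite index are required to be free, then the groups $\BS(1,n)=\langle a,t\mid t^{-1}at=a^n\rangle$, $n\neq 0$, have to be added to the list. We prove the conjecture, in this stronger form, for all virtually indicable groups.

\begin{theorem}\label{t:main}
Let $G$ be a finitely presented group with a finite index subgroup that maps onto $\Z$. If every finitely generated subgroup of infinite index in $G$ is free, then $G$ is a free group, a surface group, or $\BS(1,n)$ for some $n\neq0$.
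\end{theorem}

For $|n|\ge2$ the subgroup $\Z[1/n]$ of $\BS(1,n)$ is not free. So, if {\it every} subgroup of infinite index in such a $G$ is free, then $G$ is a free group or a surface group. Finite presentation cannot be weakened to finite generation in Theorem~\ref{t:main}, see Example~\ref{e:metabelian}. We prove nothing about groups that are not virtually indicable, and for these the conjecture remains open.

Theorem~\ref{t:main} makes no assumption of hyperbolicity, cubulation, or residual finiteness. It applies to every group with a finite presentation having more generators than relations, and to every non-trivial finitely presented locally indicable group. The closest earlier result is the following.

\begin{theorem}[Wilton {\cite[Theorems~A and D]{wilton}}]\label{t:wilton}
Let $G$ be a group that is neither free nor a surface group.
\begin{enumerate}
\item If $G$ is hyperbolic and cubulated,\footnote{the fundamental group of a compact non-positively curved cube complex} then it has a one-ended quasiconvex subgroup of infinite index.
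\item If $G$ is an infinite one-relator group, then it has a non-free subgroup of infinite index.
\end{enumerate}
\end{theorem}

Part~(1) is used in our proof. The two-generator case of (2) is due to Gardam--Kielak--Logan \cite{gkl}, and there the subgroup produced need not be finitely generated. Wilton asked whether a finitely generated one exists \cite[Question~5.4]{wilton}, see also \cite[Section~2.5.6]{lnb}. The answer is a special case of Theorem~\ref{t:main}, since the two-generator surface groups are $\BS(1,\pm1)$.

\begin{corollary}\label{c:one-relator}
A two-generator one-relator group that is neither free nor isomorphic to some $\BS(1,n)$ has a finitely generated non-free subgroup of infinite index.\qed
\end{corollary}

This corollary can also be deduced from Theorem~\ref{t:wilton}(1) and the recent preprints \cite{openai1,openai2}, according to which one-relator groups without Baumslag--Solitar subgroups are hyperbolic and virtually compact special. Those results are about one-relator groups, and we do not use them.

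Under the hypothesis of Theorem~\ref{t:main}, the kernel of a map onto $\Z$ is locally free. Most of the paper is spent on a dichotomy for groups with such a kernel. The {\it mapping torus} of an injective endomorphism $\psi$ of a free group $F$ is $\langle F,t\mid t^{-1}xt=\psi(x),\ x\in F\rangle$. We call $\psi$ {\it fully irreducible} if no positive power of $\psi$ takes a non-trivial proper free factor into a conjugate of itself.

\begin{theorem}\label{t:dichotomy}
Let $G$ be a finitely presented group that maps onto $\Z$ with locally free kernel. Then, one of the following holds.
\begin{enumerate}
\item $G$ is an HNN extension of a finite rank free group over a finitely generated subgroup, and the action on the Bass--Serre tree is acylindrical.\footnote{all sufficiently long segments have trivial pointwise stabilizer}
\item $G$ contains the mapping torus of a fully irreducible injective endomorphism of a non-trivial finite rank free group.
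\end{enumerate}
\end{theorem}

If the kernel is free, or more generally if $G$ is itself the mapping torus of a free group of any rank, then the presentations of Feighn--Handel \cite{fh} are available. In that situation Theorem~\ref{t:dichotomy} is essentially contained in the work of Linton \cite{linton}, who proves much more about the geometry of $G$. What is new here is the passage from free to locally free kernels, where no such presentations exist (Example~\ref{e:two-sided}).

The proof of Theorem~\ref{t:dichotomy} has three parts. Let $N$ be the kernel, and measure a finitely generated subgroup of $N$ by the least rank of a subgroup of $N$ containing it. A theorem of Jaikin-Zapirain \cite{jaikin} shows that having a common overgroup of least rank is an equivalence relation. We call a subgroup {\it periodic} if it is equivalent to its conjugate by some element outside $N$ (Section~\ref{s:kernels}).

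The group $N$ is an amalgam of finite rank free groups along a line, and each finite piece of this amalgam is free. A piece therefore acts on two trees, its Bass--Serre tree and a Cayley tree. Their product contains a cocompact subcomplex in which the fiber over an edge of the Cayley tree is a finite forest. This construction is taken from Diao--Feighn \cite{df}; related arguments are in \cite{bf:outer} and \cite{guirardel:core}. Finiteness of the forests implies that the splitting of $G$ is acylindrical unless there is a periodic subgroup (Section~\ref{s:products}).

Finally, a periodic subgroup gives rise to a smaller HNN extension in which all the pieces have the same rank. A valence one vertex of a forest provides a free splitting of a special kind, and splittings of this kind have common refinements (Section~\ref{s:private}). If the HNN extension is not ascending, then a vertex group of a finest such splitting is a periodic subgroup of smaller rank. So a periodic subgroup of least rank gives a mapping torus (Section~\ref{s:least}).

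Theorem~\ref{t:main} is deduced in Section~\ref{s:final}, which is the only place where hyperbolic groups and cube complexes are used.

\section{Locally free kernels}\label{s:kernels}

All trees are simplicial and all actions are without inversions. Our reference for Bass--Serre theory is \cite{serre}. A group acting on a tree is {\it elliptic} if it fixes a vertex. A finitely generated group that is not elliptic has a unique minimal invariant subtree, the union of the axes of its hyperbolic elements.

\subsection{HNN decompositions}
We need the following form of a theorem of Bieri--Strebel \cite{bs}.

\begin{lemma}\label{l:hnn}
Let $H$ be finitely presented and let $\phi\colon H\to\Z$ be a homomorphism. Suppose that $H$ is generated by a finitely generated subgroup $J$ of $\ker\phi$ and an element $t$ with $\phi(t)\ne0$. For $k\ge1$ set
$$F=\langle t^iJt^{-i}: 0\le i\le k\rangle,\qquad A=\langle t^iJt^{-i}: 0\le i<k\rangle.$$
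If $k$ is large, then $H$ is the HNN extension of $F$ with stable letter $t$ and associated subgroups $A$ and $tAt^{-1}$.
\end{lemma}

\begin{proof}
The abstract HNN extension is generated by $J$ and its stable letter, and it maps onto $H$. Take a finite presentation of $H$ whose generators are $t$ and generators of $J$. Each relator has exponent sum zero in $t$. So, for large $k$, each relator is conjugate to a word in the elements $t^ixt^{-i}$, with $x$ a generator of $J$ and $0\le i\le k$. This word is trivial in $F$. All relations of $H$ therefore hold in the HNN extension.
\end{proof}

\begin{notation}\label{n:line}
For a decomposition as in Lemma~\ref{l:hnn}, set
$$F_i=t^iFt^{-i},\qquad A_i=t^iAt^{-i},\qquad L_{[i,j]}=\langle F_i,\dots,F_j\rangle.$$
The kernel of $\phi$ is the fundamental group of a line of groups with vertex groups $F_i$ and edge groups $A_i=F_{i-1}\cap F_i$. In particular,
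\begin{equation}\label{eq:amalgam}
L_{[i,j]}=L_{[i,l-1]}*_{A_l}L_{[l,j]}\qquad\text{for } i<l\le j.
\end{equation}
\end{notation}

{\sl Until the end of Section~\ref{s:least}, $G$ is a finitely presented group and $\phi\colon G\to\Z$ is an epimorphism whose kernel $N$ is locally free.} Choose $t$ with $\phi(t)=1$. Multiplying the members of a finite generating set by powers of $t$ moves them into $N$, and so Lemma~\ref{l:hnn} applies to $G$. We fix the resulting decomposition and write $S$ for its Bass--Serre tree. The vertex and edge stabilizers of $S$ are finitely generated subgroups of $N$, hence are free of finite rank.

\begin{example}\label{e:two-sided}
Let $G=\langle a,b,t\mid tat^{-1}=a^2,\ t^{-1}bt=b^2\rangle$ with $\phi(t)=1$. Then, $N=\Z[1/2]*\Z[1/2]$ is locally free. Suppose that $N$ is the union of the conjugates $t^iPt^{-i}$ of a subgroup $P$, and that these conjugates are nested. Depending on the direction of the nesting, $P$ contains $t^{-i}at^i$ for all large $i$ or $t^ibt^{-i}$ for all large $i$. Either way, $P$ contains a copy of $\Z[1/2]$. So $\phi$ does not come from a description of $G$ as the mapping torus of a free group, even one of infinite rank.
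\end{example}

\subsection{Hulls}
The next theorem is a consequence of the $L^2$--subgroup rigidity of free groups.

\begin{theorem}[Jaikin-Zapirain {\cite[Section~1]{jaikin}}]\label{t:jaikin}
Let $K$ be a finitely generated subgroup of a finite rank free group $L$. If $J$ and $J'$ have least rank among the subgroups of $L$ that contain $K$, then so does $\langle J,J'\rangle$.
\end{theorem}

\begin{definition}
For a finitely generated $K\le N$, let $\delta(K)$ be the least rank of a finitely generated subgroup of $N$ containing $K$. A subgroup realizing this minimum is a {\it hull} of $K$. We write $K\sim K'$ if some subgroup is a hull of both $K$ and $K'$.
\end{definition}

The function $\delta$ is monotone under inclusion and vanishes only on the trivial group. Both $\delta$ and $\sim$ are invariant under conjugation by $G$.

\begin{lemma}\label{l:hulls}
The following hold for finitely generated subgroups of $N$.
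\begin{enumerate}
\item Two hulls of $K$ generate a hull of $K$.
\item The relation $\sim$ is an equivalence relation.
\item If $K\le K'$ and $\delta(K)=\delta(K')$, then $K\sim K'$.
\item If $\delta(P)=\rk P$ and $V$ is a free factor of $P$, then $\delta(V)=\rk V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Theorem~\ref{t:jaikin} in the free group generated by the two hulls. For (2), only transitivity is at issue. A common hull of $K$ and $K'$ and a common hull of $K'$ and $K''$ generate, by (1), a subgroup of rank $\delta(K)=\delta(K')=\delta(K'')$. It is a hull of both $K$ and $K''$. In (3), any hull of $K'$ is a hull of $K$. For (4), write $P=V*V'$ and let $J$ be a hull of $V$. Since $P\le\langle J,V'\rangle$, we have $\rk V+\rk V'=\delta(P)\le\delta(V)+\rk V'$.
\end{proof}

\begin{definition}
A non-trivial finitely generated $K\le N$ is {\it periodic} if $K\sim gKg^{-1}$ for some $g\in G\setminus N$.
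\end{definition}

In Example~\ref{e:two-sided}, the subgroups $\langle a\rangle$, $\langle b\rangle$, and $\langle a,b\rangle$ are periodic.

\section{Products of trees}\label{s:products}

\subsection{Finite forests}\label{s:forests}
Let $L$ be a finite rank free group acting cocompactly on a tree $R$ with finitely generated vertex and edge stabilizers. Let $T$ be a Cayley tree of $L$. For a vertex or edge $s$ of $R$, let $T_s\subset T$ be the minimal subtree of the stabilizer $L_s$, with $T_s=\emptyset$ if $L_s$ is trivial. The graph $L_s\backslash T_s$ is finite. Following \cite[Sections~5 and 7]{df}, we consider the complex $\bigcup_s s\times T_s\subset R\times T$. Its fiber over an edge $e$ of $T$ is
$$X_e=\{s : e\subset T_s\}.$$

\begin{lemma}\label{l:forest}
$X_e$ is a finite subforest of $R$.
\end{lemma}

\begin{proof}
If $v$ is an endpoint of the edge $s$ then $T_s\subset T_v$, and so $X_e$ is a subgraph of $R$. Fix a vertex or edge $s$. We have $gs\in X_e$ if and only if $g^{-1}e\subset T_s$. Since $L$ acts freely on the edges of $T$, the rule $gs\mapsto L_sg^{-1}e$ is an injection from $X_e\cap Ls$ to the finite set of edges of $L_s\backslash T_s$. There are only finitely many orbits $Ls$.
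\end{proof}

A {\it segment} is a finite reduced edge path. Stabilizers of segments are always pointwise stabilizers.

\begin{corollary}\label{c:orbits}
There are only finitely many $L$--orbits of segments of $R$ with non-trivial stabilizer.
\end{corollary}

\begin{proof}
Suppose that $x\neq1$ fixes the segment $\gamma$, and let $e$ be an edge on the axis of $x$ in $T$. This axis lies in $T_s$ for every cell $s$ of $\gamma$. Hence, $\gamma\subset X_e$. The forests $X_e$ are finite and fall into finitely many orbits.
\end{proof}

\subsection{Acylindricity}
We return to the $G$--tree $S$. Its vertices are the cosets $gF$. Give $gF$ the {\it height} $\phi(g)$, so that the heights of adjacent vertices differ by one. The {\it span} of a segment is the difference between the largest and the smallest height of its vertices.

\begin{lemma}\label{l:span}
The stabilizer $G_\gamma$ of a segment $\gamma$ of $S$ is finitely generated. For each $n$, there are only finitely many $G$--orbits of segments with span at most $n$ and non-trivial stabilizer.
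\end{lemma}

\begin{proof}
Consider the subgraph of $S$ spanned by the vertices with heights in $[0,n]$, and let $S_n$ be its component containing the vertex $F$. This is the Bass--Serre tree of the amalgam $L_{[0,n]}=F_0*_{A_1}\cdots*_{A_n}F_n$, and the $G$--stabilizers of its cells lie in $L_{[0,n]}$. A segment of span at most $n$ is translated into $S_n$ by moving one of its lowest vertices to $F$. The group $L_{[0,n]}$ is a finitely generated subgroup of $N$ and so is free. The first statement now follows from Howson's theorem \cite{howson}, and the second from Corollary~\ref{c:orbits}.
\end{proof}

\begin{proposition}\label{p:acylindrical}
If $N$ has no periodic subgroup, then the action of $G$ on $S$ is acylindrical.
\end{proposition}

\begin{proof}
Let $d(n)$ be the largest value of $\delta(G_\gamma)$ over segments $\gamma$ of span at least $n$. This is a non-increasing sequence of integers in $[0,\rk F]$. Choose $d$ and $n_0\ge1$ so that $d(n)=d$ for all $n\ge n_0$.

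If $d=0$, then every segment with non-trivial stabilizer has span less than $n_0$. By Lemma~\ref{l:span} these segments have bounded length, and we are done.

Suppose that $d>0$. Let $m$ be the number of orbits of segments with span $n_0$ and non-trivial stabilizer. Choose a segment $\gamma$ of span at least $n_0+m$ with $\delta(G_\gamma)=d$, and let $h$ be its smallest height. For $0\le i\le m$, there is a subsegment $\gamma_i$ of $\gamma$ whose smallest height is $h+i$ and whose largest height is $h+i+n_0$. Since $G_\gamma\le G_{\gamma_i}$,
$$d=\delta(G_\gamma)\le\delta(G_{\gamma_i})\le d(n_0)=d.$$
By Lemma~\ref{l:hulls}(2) and (3), the groups $G_{\gamma_i}$ are all equivalent. By the choice of $m$, there are $i\neq j$ and $g\in G$ with $\gamma_j=g\gamma_i$. Then, $\phi(g)=j-i\neq0$ and $G_{\gamma_i}\sim G_{\gamma_j}=gG_{\gamma_i}g^{-1}$. Thus $G_{\gamma_i}$ is periodic, contrary to hypothesis.
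\end{proof}

\section{Private splittings}\label{s:private}

{\sl In this section, $P$ is a finite rank free group and $A$ is a non-trivial finitely generated subgroup.} A {\it free splitting} of $P$ is an action of $P$ on a tree with trivial edge stabilizers. It need not be minimal or cocompact, and a point is allowed. Given a free splitting, $P$ is the free product of a free group and of one vertex stabilizer from each orbit of vertices. In particular, vertex stabilizers are free factors, and their ranks, summed over orbits, total at most $\rk P$.

\begin{definition}
A free splitting $T$ of $P$ is {\it $A$--private} if there is a non-empty $A$--invariant subtree $U\subset T$ such that $U\cap gU$ contains no edge for all $g\in P\setminus A$. We call $U$ a {\it witness}.
\end{definition}

The translates of $U$ form a transverse family of the kind used by Guirardel \cite{guirardel:limit}. If $A\le P'\le P$, then an $A$--private splitting of $P$ restricts to an $A$--private splitting of $P'$.

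\subsection{Existence}
The next lemma is the first collapse in the proof of the generalized Shenitzer--Swarup theorem \cite[Lemma~7.1]{df}, stated in the form that we need.

\begin{lemma}\label{l:existence}
Suppose that $P$ and $P'$ are finitely generated and that $L=P*_AP'$ is free. Then, one of $P$ and $P'$ has an $A$--private splitting in which $A$ is not elliptic.
\end{lemma}

\begin{proof}
Use the notation of Section~\ref{s:forests}, with $R$ the Bass--Serre tree of the amalgam. Let $s$ be the base edge of $R$, with stabilizer $A$. Since $A\neq1$, there is an edge $e$ in $T_s$. The finite forest $X_e$ contains an edge, and so it has a vertex $v$ of valence one. After translating $e$ by an element of $L$, we may assume that the edge of $X_e$ at $v$ is $s$. After possibly exchanging $P$ and $P'$, we may assume that the stabilizer of $v$ is $P$. The other edges of $R$ at $v$ are the $gs$ with $g\in P\setminus A$. Therefore,
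\begin{equation}\label{eq:leaf}
\text{for } g\in P,\qquad e\subset gT_s\iff g\in A.
\end{equation}

Collapse every edge of $T$ that is not in the $P$--orbit of $e$. The result is a free splitting of $P$. Let $U$ be the image of $T_s$. If $g,h\in P$ and $he\subset U\cap gU$, then $h^{-1}$ and $h^{-1}g$ lie in $A$ by \eqref{eq:leaf}, and so $g\in A$. Thus $U$ is a witness. The edge $e$ lies on the axis of an element of $A$, and this element is still hyperbolic after the collapse.
\end{proof}

\subsection{Refining}

\begin{lemma}\label{l:refine}
If $T_1$ and $T_2$ are $A$--private splittings of $P$, then there is an $A$--private splitting whose vertex set is the $P$--set $V(T_1)\times V(T_2)$.
\end{lemma}

\begin{proof}
Let $U_1$ and $U_2$ be witnesses. Since $P$ acts freely on the edges of $T_1$, an equivariant map $p$ from the edges of $T_1$ to the vertices of $T_2$ may be prescribed arbitrarily on orbit representatives. For each orbit that contains an edge of $U_1$, choose the representative $e$ in $U_1$ and choose $p(e)$ in $U_2$. If $ge$ also lies in $U_1$, then $g\in A$ and so $p(ge)\in U_2$. Hence, $p$ takes every edge of $U_1$ into $U_2$. Set
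$$T=\big(V(T_1)\times T_2\big)\ \cup\ \bigcup_e\, e\times\{p(e)\}\ \subset\ T_1\times T_2.$$
Collapsing each tree $\{v\}\times T_2$ gives $T_1$, and so $T$ is a tree. An edge of $T$ projects to an edge in one of the two factors, and so has trivial stabilizer.

The subgraph $U=T\cap(U_1\times U_2)$ is $A$--invariant. It consists of the trees $\{v\}\times U_2$ for $v\in V(U_1)$, joined by one edge over each edge of $U_1$, and so it is connected. An edge of $U\cap gU$ projects to an edge of $U_1\cap gU_1$ or of $U_2\cap gU_2$, which forces $g\in A$. Thus $U$ is a witness.
\end{proof}

\begin{definition}
An $A$--private splitting of $P$ is {\it finest} if each of its vertex stabilizers is elliptic in every $A$--private splitting of $P$.
\end{definition}

\begin{proposition}\label{p:finest}
$P$ has a finest $A$--private splitting. If $A$ is not a free factor of $P$, then every $A$--private splitting has a non-trivial vertex stabilizer.
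\end{proposition}

\begin{proof}
For a free splitting $T$ of a non-trivial finite rank free group $V$, set
$$c(V,T)=\sum(2\rk V_x-1),$$
where $x$ runs over representatives of the orbits of vertices with non-trivial stabilizer. We have $0\le c(V,T)\le 2\rk V-1$. In the case of equality on the right, the sum has one term, given by a free factor of full rank, and so $V$ is elliptic.

A point is an $A$--private splitting, so we may choose an $A$--private $T_1$ with $c(P,T_1)$ minimal. Let $T_2$ be any $A$--private splitting and let $T$ be given by Lemma~\ref{l:refine}. The $P$--orbits of vertices of $T$ lying over the orbit of $v\in V(T_1)$ correspond to the $P_v$--orbits of vertices of $T_2$. Summing over the orbits of vertices $v$ with $P_v\neq1$,
$$c(P,T)=\sum c(P_v,T_2)\le\sum(2\rk P_v-1)=c(P,T_1).$$
By minimality equality holds in each term, and so each $P_v$ is elliptic in $T_2$. Thus $T_1$ is finest.

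Now suppose that $P$ acts freely on an $A$--private splitting $T$ with witness $U$. The map of graphs $A\backslash U\to P\backslash T$ induces the inclusion $A\le P$ and is injective on edges. It is therefore an identification of vertices followed by the inclusion of a subgraph. Each of these takes the fundamental group isomorphically to a free factor. Hence, $A$ is a free factor of $P$.
\end{proof}

\section{Periodic subgroups of least rank}\label{s:least}

{\sl In this section, we assume that $N$ has a periodic subgroup.} Choose one, $K$, with $r=\delta(K)$ as small as possible. We will no longer need the stable letter of $G$, and we now use $t$ for an element of $G\setminus N$ such that $K\sim tKt^{-1}$. Let $J$ be a common hull of $K$ and $tKt^{-1}$, and set $H=\langle J,t\rangle$. The goal is:

\begin{proposition}\label{p:torus}
$H$ is the mapping torus of a fully irreducible injective endomorphism of a free group of rank $r$.
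\end{proposition}

\subsection{A decomposition of $H$}
Set $K_i=t^iKt^{-i}$, $J_i=t^iJt^{-i}$, and $J_{[i,j]}=\langle J_i,\dots,J_j\rangle$.

\begin{lemma}\label{l:constant}
For all $i\le j$, $\rk J_{[i,j]}=\delta(J_{[i,j]})=r$.
\end{lemma}

\begin{proof}
It suffices to show that $J_{[i,j]}$ is a hull of $K_{j+1}$. This holds for $j=i$. If it holds for $j$, then $J_{[i,j]}$ and $J_{j+1}$ are both hulls of $K_{j+1}$. By Lemma~\ref{l:hulls}(1), $J_{[i,j+1]}$ has rank $r$. It contains $K_{j+2}$, and so it is a hull of $K_{j+2}$.
\end{proof}

\begin{lemma}\label{l:fp}
$H$ is finitely presented.
\end{lemma}

\begin{proof}
The group $H\cap N$ is the increasing union of the groups $J_{[-n,n]}$. Let $s$ be a vertex or an edge of $S$. Since $G_s\le N$, the stabilizer $H\cap G_s$ is the increasing union of the groups $J_{[-n,n]}\cap G_s$. Each of these is an intersection of subgroups of ranks $r$ and $\rk G_s$ in the free group $\langle J_{[-n,n]},G_s\rangle$. By Howson's inequality \cite{howson}, its rank is bounded independently of $n$. An increasing sequence of subgroups of bounded rank in the free group $G_s$ is eventually constant \cite{takahasi}. So $H\cap G_s$ is free of finite rank.

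Being finitely generated, $H$ acts cocompactly on some subtree of $S$. It is therefore the fundamental group of a finite graph of finite rank free groups.
\end{proof}

Apply Lemma~\ref{l:hnn} to $H$, $J$, and $t$. {\sl For the rest of this section, $F$, $A$, and the symbols of Notation~\ref{n:line} refer to this decomposition of $H$.} Each $A_i$ and each $L_{[i,j]}$ is one of the groups in Lemma~\ref{l:constant}. Hence,
\begin{equation}\label{eq:rank}
\rk A_i=\delta(A_i)=\rk L_{[i,j]}=\delta(L_{[i,j]})=r.
\end{equation}
For $n\ge1$ set $P_n=L_{[-n,-1]}$, so that $A\le P_1\le P_2\le\cdots$. By \eqref{eq:rank}, $A$ is not contained in a proper free factor of any $P_n$.

\begin{lemma}\label{l:side}
After possibly replacing $t$ by $t^{-1}$ and $A$ by $tAt^{-1}$, every $P_n$ has an $A$--private splitting in which $A$ is not elliptic.
\end{lemma}

\begin{proof}
By \eqref{eq:amalgam}, the free group $L_{[-n,n-1]}$ is $P_n*_AL_{[0,n-1]}$. By Lemma~\ref{l:existence}, one of the two factors has a splitting of the required kind. The same side occurs for infinitely many $n$, and then for all $n$ by restriction. The replacement in the statement describes the same HNN extension with the opposite stable letter. It turns the pair $(P_n,A)$ into $(L_{[1,n]},A_1)$, which is conjugate to $(L_{[0,n-1]},A)$.
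\end{proof}

We assume from now on that the conclusion of Lemma~\ref{l:side} holds. Equations \eqref{eq:amalgam} and \eqref{eq:rank} are unaffected by the replacement.

\subsection{Shifting a private splitting}

\begin{lemma}\label{l:shift}
Let $m\ge1$, $j\ge0$, and $n\ge m+j$. If $T$ is an $A$--private splitting of $P_n$, then its restriction to $t^{-j}P_mt^j$ is $t^{-j}At^j$--private.
\end{lemma}

\begin{proof}
This is clear for $j=0$, so let $j\ge1$. By \eqref{eq:amalgam},
$$P_{m+j}=(t^{-j}P_mt^j)*_{A_{-j}}P_j.$$
In particular, the two factors intersect in $A_{-j}=t^{-j}At^j$. If $P_j$ fixes a vertex of $T$, then so does $A_{-j}$, and this vertex is a witness. Otherwise, let $W$ be the minimal $P_j$--subtree of $T$. It is $A_{-j}$--invariant, and we will show that it is a witness. Let $U$ be a witness for $A$.

We claim that every edge $e$ of $W$ lies in $hU$ for some $h\in P_j$. Collapse all edges of $T$ outside the $P_j$--orbit of $e$. This gives a free splitting of $P_j$ in which $P_j$ is not elliptic, because $e$ lies on an axis. If the claim fails for $e$, then $U$ is collapsed to a vertex. But then $A$ lies in a proper free factor of $P_j$, which is impossible.

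Now let $g\in t^{-j}P_mt^j$ and suppose that $W\cap gW$ contains an edge. By the claim, this edge lies in $hU\cap gh'U$ for some $h,h'\in P_j$. Hence, $h^{-1}gh'\in A\le P_j$. So $g\in P_j\cap t^{-j}P_mt^j=A_{-j}$.
\end{proof}

\subsection{Consequences of minimality}

\begin{lemma}\label{l:ascending}
$A=t^{-1}Ft$.
\end{lemma}

\begin{proof}
Recall that $P_1=F_{-1}=t^{-1}Ft$. Suppose that $A\neq P_1$. We will find a periodic subgroup $M$ with $\delta(M)<r$.

For each $n$, let $T_n$ be a finest $A$--private splitting of $P_n$. A vertex stabilizer $V$ of $T_n$ is elliptic in the splitting given by Lemma~\ref{l:side}, and so it is a proper free factor of $P_n$. By \eqref{eq:rank} and Lemma~\ref{l:hulls}(4),
$$\delta(V)=\rk V<r.$$
Since $A$ is a proper subgroup of $P_1$ of the same rank, it is not a free factor. By Proposition~\ref{p:finest}, $T_1$ has a non-trivial vertex stabilizer. Among the vertex stabilizers of all the $T_n$, choose one of largest rank. Call it $M$, say that it belongs to $T_m$, and set $\rho=\rk M$. Thus $1\le\rho=\delta(M)<r$.

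Let $n=m+r$ and $0\le j\le r$. Let $P_m$ act on $T_n$ through $x\mapsto t^{-j}xt^j$. By Lemma~\ref{l:shift}, this is an $A$--private splitting of $P_m$. Since $T_m$ is finest, $M$ is elliptic in it. In other words, $t^{-j}Mt^j$ is contained in a vertex stabilizer $V_j$ of $T_n$. By the choice of $M$,
$$\rho=\delta(t^{-j}Mt^j)\le\delta(V_j)\le\rho,$$
and so $t^{-j}Mt^j\sim V_j$ by Lemma~\ref{l:hulls}(3).

Since $P_n$ has rank $r$, there are at most $r$ orbits of vertices of $T_n$ with non-trivial stabilizer. So $V_k=xV_jx^{-1}$ for some $x\in P_n$ and some $0\le j<k\le r$. By Lemma~\ref{l:hulls}(2), $t^{-k}Mt^k\sim xt^{-j}Mt^jx^{-1}$. That is, $M\sim gMg^{-1}$ for $g=t^kxt^{-j}$. As $\phi(g)=(k-j)\phi(t)\neq0$, the subgroup $M$ is periodic. This contradicts the minimality of $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:torus}]
By Lemma~\ref{l:ascending}, the associated subgroups of the HNN extension $H$ are $A$ and $F$. So $H$ is the mapping torus of the injective endomorphism $\psi(x)=t^{-1}xt$ of $F$.

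Suppose that $M$ is a non-trivial proper free factor of $F$ and that $x\psi^k(M)x^{-1}\le M$ for some $k\ge1$ and $x\in F$. Then, $gMg^{-1}\le M$ for $g=xt^{-k}\notin N$. Conjugate subgroups have the same $\delta$, so $M$ is periodic by Lemma~\ref{l:hulls}(3). But $\delta(M)\le\rk M<r$, which is again a contradiction. Hence, $\psi$ is fully irreducible.
\end{proof}

\begin{remark}
The minimality of $r$ is needed in Lemma~\ref{l:ascending}. In Example~\ref{e:two-sided}, the periodic subgroup $\langle a,b\rangle$ gives $H=G$, which is not ascending in either direction.
\end{remark}

\section{Proof of the Main Theorem}\label{s:final}

\begin{proof}[Proof of Theorem~\ref{t:dichotomy}]
If the kernel has no periodic subgroup, then (1) holds by Proposition~\ref{p:acylindrical}. Otherwise, (2) holds by Proposition~\ref{p:torus}.
\end{proof}

Each of the two alternatives leads to a cubulation theorem. We collect the results that we need.

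\begin{theorem}\label{t:acyl cubulated}
An acylindrical HNN extension of a finite rank free group over a finitely generated subgroup is hyperbolic and has a cubulated subgroup of finite index.
\end{theorem}

Indeed, such a group is hyperbolic by the Bestvina--Feighn combination theorem \cite{bf:combination}, and its vertex group is quasiconvex by \cite{kapovich}. The edge group, being finitely generated in the free vertex group, is then also quasiconvex. So the group has a quasiconvex hierarchy, and it is virtually compact special by Wise's theorem \cite[Theorem~13.3]{wise}.

\begin{theorem}\label{t:torus cubulated}
Let $H$ be the mapping torus of an injective endomorphism $\psi$ of a finite rank free group.
\begin{enumerate}
\item {\rm(Mutanguha \cite{mutanguha})} If $H$ contains no $\BS(1,d)$ with $d\ge1$, then $H$ is hyperbolic.
\item {\rm(Hagen--Wise \cite{hw})} If $H$ is hyperbolic and $\psi$ is irreducible, in particular if $\psi$ is fully irreducible, then $H$ is cubulated.
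\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:virtual}
Let $G$ be a finitely generated torsion-free group with a subgroup $G'$ of finite index.
\begin{enumerate}
\item {\rm(Stallings \cite{stallings})} If $G'$ is free, then $G$ is free.
\item {\rm(Eckmann--M\"uller \cite{em})} If $G'$ is a surface group, then so is $G$.
\item If $G'\cong\BS(1,d)$ with $d\neq0$, then $G\cong\BS(1,n)$ for some $n\neq0$.
\end{enumerate}
\end{theorem}

In (3), $G$ has cohomological dimension two by Serre's theorem \cite[VIII.3.1]{brown}, and the finitely generated elementary amenable groups of cohomological dimension two are the groups $\BS(1,n)$, see \cite{kll}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Since $G$ is infinite, its finite subgroups have infinite index and so are trivial. By Theorem~\ref{t:virtual}, it is enough to find a finite index subgroup that is free, a surface group, or some $\BS(1,d)$. The hypothesis on subgroups passes to subgroups of finite index, so we may assume that $G$ itself maps onto $\Z$. The kernel has infinite index and is therefore locally free. Thus Theorem~\ref{t:dichotomy} applies.

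By hypothesis, every finitely generated non-free subgroup of $G$ has finite index. In particular, we are done if $G$ contains some $\BS(1,d)$ with $d\ge1$. Assume that it does not. We claim that $G$ has a cubulated hyperbolic subgroup $G'$ of finite index.

In case~(1) of Theorem~\ref{t:dichotomy}, this is Theorem~\ref{t:acyl cubulated}. In case~(2), let $G'$ be the mapping torus. It is finitely generated and not cyclic, and it has Euler characteristic zero. So it is not free, and it has finite index. By Theorem~\ref{t:torus cubulated}, it is hyperbolic and cubulated. This proves the claim.

A one-ended quasiconvex subgroup of $G'$ is finitely generated and not free, and so it has finite index. By Theorem~\ref{t:wilton}(1), $G'$ is a free group or a surface group.
\end{proof}

\begin{example}\label{e:metabelian}
Let $m\ge1$ and $n\neq0$ be coprime, and let $G=\Z[1/mn]\rtimes\Z$ with the generator of $\Z$ acting by multiplication by $n/m$. Suppose that a subgroup has non-trivial image in $\Z$. Its intersection with $\Z[1/mn]$ is a module over $\Z[(n/m)^{\pm k}]=\Z[1/mn]$ for some $k\ge1$, and so is trivial or of finite index. It follows that every finitely generated subgroup of infinite index in $G$ is cyclic. For $m=1$, this shows that every $\BS(1,n)$ does occur in Theorem~\ref{t:main}. For $m,|n|\ge2$, the group $G$ is finitely generated but not finitely presented \cite{bs}.
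\end{example}

Two questions are left open by our argument.

\begin{question}
Does the conclusion of Theorem~\ref{t:main} hold if virtual indicability is replaced by the existence of a non-trivial amalgam decomposition?
\end{question}

\begin{question}
If $G$ in Theorem~\ref{t:main} is only assumed to be finitely generated, is every additional example virtually one of the groups in Example~\ref{e:metabelian}?
\end{question}

For the first question, the difficulty is that two subgroups of infinite index may generate a subgroup of finite index. There is then no evident substitute for the locally free group $N$ in which hulls are taken.

\end{document}
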